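\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\begin{document}
\title{Disjoint cliques and an equitable Nullstellensatz}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a nonzero complex polynomial of degree less than $t$ in
each variable cannot vanish at all points whose coordinates split into
$t$ constant blocks of nearly equal sizes. For graph polynomials this is
the Hajnal--Szemer\'edi Theorem on disjoint cliques. The general
statement extends that theorem to matroids representable over
$\mathbb{C}$. It also yields the Chen--Lih--Wu Conjecture for several
classes of graphs, including chordal graphs, $4$-connected planar graphs
and non-regular Hamiltonian graphs.
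\end{abstract}

\section{The main result}

A partition of a finite set is \emph{equitable} if the sizes of its
classes, which may be empty, differ by at most one. An \emph{equitable
$t$-coloring} of a graph is an equitable partition of its vertices into
$t$ independent sets.

Alon and Frankl \cite{AF} studied graphs in which both the clique number
and the matching number are bounded. Each of these restrictions forbids
some number of disjoint copies of a complete graph. The central result
on such restrictions is the Hajnal--Szemer\'edi Theorem \cite{HS}: a
graph with $rt$ vertices and minimum degree at least $(r-1)t$ contains
$t$ disjoint copies of $K_r$. Equivalently, every graph with maximum
degree less than $t$ has an equitable $t$-coloring.

Li and Li \cite{LL} showed that Tur\'an's Theorem, which forbids a single
clique, is a special case of a statement about polynomials. Here we show
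that the same is true of the Hajnal--Szemer\'edi Theorem. The earlier
proofs of it that we know, such as \cite{HS,KK1}, are recoloring
arguments. Call a point $a\in\mathbb{C}^n$ \emph{$t$-equitable} if there
is an equitable partition of $[n]=\{1,\ldots,n\}$ into $t$ classes so
that $a_i=a_j$ whenever $i$ and $j$ lie in the same class.

\begin{theo}
\label{t11}
Let $n,t\geq 1$, and let $P\in\mathbb{C}[x_1,\ldots,x_n]$ be a nonzero
polynomial of degree less than $t$ in each variable. Then $P(a)\neq 0$
for some $t$-equitable point $a$.
\end{theo}

The polynomial of a graph $G$ on $[n]$ is
$$
P_G=\prod_{i<j,\ ij\in E(G)}(x_i-x_j).
$$
Its degree in $x_i$ is the degree of $i$, and it is nonzero at some
$t$-equitable point iff $G$ has an equitable $t$-coloring. So the case
$P=P_G$ is the Hajnal--Szemer\'edi Theorem.

If the classes may have arbitrary sizes, Theorem \ref{t11} reduces to
the elementary lemma behind the Combinatorial Nullstellensatz \cite{Al}.
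In that lemma the $t$ values can be prescribed and the field is
arbitrary. Neither is true here: for $n=rt$ the polynomial
$x_1+\cdots+x_n$ vanishes at an equitable point if the $t$ values sum to
zero, and also if the characteristic divides $r$. The degree bound is
sharp for all $n>t$, as $P_{K_{t+1}}$ shows.

Working with arbitrary polynomials also gives new results for graphs,
since one can modify $P_G$ so as to lower its degrees. Chen, Lih and Wu
\cite{CLW} conjectured that a connected graph with maximum degree $t$
has an equitable $t$-coloring unless it is complete, an odd cycle, or
$K_{t,t}$ with $t$ odd. The known cases include $t\leq 4$
\cite{CLW,KK3}, bipartite graphs \cite{LW}, planar graphs with
$t\geq 8$ \cite{KLX}, and graphs whose vertices of degree $t$ form an
independent set \cite{KK2}.

\begin{theo}
\label{t12}
A graph $G$ with maximum degree at most $t$ has an equitable
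$t$-coloring if one of the following holds.
\begin{enumerate}
\item[(i)] There are vertex-disjoint paths in $G$, each ending at a
vertex of degree less than $t$, so that the vertices of degree $t$ lying
on none of them form an independent set.
\item[(ii)] $G$ is connected, is not complete, and has a cycle that
misses exactly one vertex.
\end{enumerate}
\end{theo}

\begin{coro}
\label{c13}
The Chen--Lih--Wu Conjecture holds for chordal graphs, for graphs whose
vertices of maximum degree induce a forest, for non-regular Hamiltonian
graphs, and for $4$-connected planar graphs.
\end{coro}

We are not aware of earlier proofs for these four classes. The
conjecture in general is not proved here.

The proof of Theorem \ref{t11} uses the operators introduced by Dunkl
\cite{Du1}. Its one substantial outside ingredient is his classification
of singular polynomials \cite{Du2}, quoted as Theorem \ref{t23} below.

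\section{Proof}

The symmetric group $S_n$ acts on polynomials by permuting the
variables. Write $s_{ij}$ for the transposition of $i$ and $j$, and let
$s_{ii}$ be the identity. A polynomial $Q$ is \emph{symmetric in}
$K\subset[n]$ if $s_{ij}Q=Q$ for all distinct $i,j\in K$, and
\emph{antisymmetric in} $K$ if $s_{ij}Q=-Q$ for all such $i,j$. Both
conditions are vacuous if $|K|\leq 1$.

Let $I$ be the space of polynomials that vanish at all $t$-equitable
points. These points form an $S_n$-invariant union of linear subspaces.
Hence $I$ is $S_n$-invariant and contains the homogeneous parts of its
members.

In proving Theorem \ref{t11} and Lemma \ref{l24} we may assume that $t$
divides $n$. Indeed, add $p<t$ new variables so that $t$ divides $n+p$,
and multiply the given polynomial by the polynomial of the complete
graph on them. If the product is nonzero at a $t$-equitable point, then
the new variables lie in distinct classes, and deleting them leaves an
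equitable partition. If $n=t$ then every point is equitable and $I=0$.
So, up to the end of the proof of Lemma \ref{l24}, assume that
$$
n=rt,\qquad r\geq 2.
$$

Put $\partial_i=\partial/\partial x_i$ and define the Dunkl operators
$D_1,\ldots,D_n$ by
$$
\delta_{ij}Q=\frac{Q-s_{ij}Q}{x_i-x_j},\qquad
D_i=\partial_i-\frac1r\sum_{j\neq i}\delta_{ij}.
$$
The operator $D_i$ is homogeneous of degree $-1$ and commutes with the
permutations fixing $i$. The operator $\delta_{ij}$ commutes with
multiplication by the variables other than $x_i,x_j$. It sends
$x_i^px_j^q$ to a combination of monomials in $x_i,x_j$ in which both
exponents are less than $\max(p,q)$. This gives the following
observation.
\begin{quote}
$(*)$ If $Q$ has degree at most $t$ in each variable, then so does
$D_iQ$. Moreover, $D_iQ$ has degree less than $t$ in $x_i$ and in every
variable in which $Q$ has degree less than $t$.
\end{quote}

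The next lemma is known in the theory of rational Cherednik algebras,
see \cite{ES,Fe}. We give the proof, which explains the coefficient
$1/r$.

\begin{lemma}
\label{l21}
If $Q\in I$ then $D_iQ\in I$ for every $i$.
\end{lemma}

\begin{proof}
Fix a partition of $[n]$ into $t$ classes of size $r$, and let $B$ be the
class containing $i$. By continuity it suffices to show that $D_iQ(a)=0$
when $a$ is constant on each class and its $t$ values are distinct.

If $j\notin B$ then $a_i\neq a_j$, and both $Q$ and $s_{ij}Q$ vanish at
$a$. Thus $\delta_{ij}Q(a)=0$. If $j\in B\setminus\{i\}$ then $a_i=a_j$,
and $\delta_{ij}Q(a)=\partial_iQ(a)-\partial_jQ(a)$. Therefore
$$
D_iQ(a)=\partial_iQ(a)-\frac1r\sum_{j\in B\setminus\{i\}}
\bigl(\partial_iQ(a)-\partial_jQ(a)\bigr)
=\frac1r\sum_{j\in B}\partial_jQ(a).
$$
The last sum is the derivative of $Q$ along the line obtained by varying
the common value on $B$. All points of this line are equitable, so the
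derivative is zero.
\end{proof}

\begin{lemma}
\label{l22}
Let $k\geq 1$, and let $L(Q)$ denote the coefficient of $x_n^k$ in $Q$,
a polynomial in $x_1,\ldots,x_{n-1}$. If $Q$ has degree at most $k$ in
each variable and $D_nQ=0$, then
$$
\sum_{j<n}L(s_{jn}Q)=(n-1-rk)L(Q).
$$
\end{lemma}

\begin{proof}
The polynomial $Q-s_{jn}Q$ has degree at most $k$ in $x_n$. Hence the
coefficient of $x_n^{k-1}$ in $\delta_{nj}Q$ is $L(Q)-L(s_{jn}Q)$. Its
coefficient in $\partial_nQ$ is $kL(Q)$. Now take the coefficient of
$x_n^{k-1}$ in the equation $rD_nQ=0$.
\end{proof}

We need two results from representation theory. The irreducible
$S_n$-modules are indexed by the partitions
$\lambda=(\lambda_1\geq\lambda_2\geq\cdots)$ of $n$, where $(n)$ gives
the trivial module. The first result is standard, see \cite{Mu}: on the
module indexed by $\lambda$, every eigenvalue of the Jucys--Murphy
element
$$
\omega=\sum_{j<n}s_{jn}
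$$
equals $\lambda_i-i$ for some part $\lambda_i$. The second is the case
$\kappa=-1/r$ of the main theorem of \cite{Du2}, see also \cite{ES}.

\begin{theo}[Dunkl]
\label{t23}
Let $r\geq 2$, and let $U$ be an irreducible $S_n$-module of homogeneous
polynomials of positive degree, all annihilated by $D_1,\ldots,D_n$.
Then the partition $\lambda$ indexing $U$ has at least two parts, and
$$
\lambda_1\equiv -1 \pmod r,\qquad \lambda_2\leq r-1.
$$
\end{theo}

The idea of studying such modules through Jucys--Murphy elements is also
taken from \cite{Du2}.

\begin{proof}[Proof of Theorem \ref{t11}]
Let $W$ be the space of members of $I$ that have degree less than $t$ in
each variable, and suppose that $W\neq 0$. Let $d$ be the least degree of
a nonzero homogeneous member of $W$. Clearly $d>0$. By $(*)$ and Lemma
\ref{l21} each $D_i$ maps $W$ into itself, so it annihilates the
homogeneous members of degree $d$. These form an $S_n$-module. Let $U$ be
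an irreducible submodule of it, indexed by $\lambda$.

Let $k$ be the largest degree that a member of $U$ has in a single
variable, so that $1\leq k<t$. Define $L$ as in Lemma \ref{l22}. Since
$U$ is $S_n$-invariant, $L$ is not identically zero on $U$. By the lemma,
$L$ vanishes on the image of $U$ under $\omega-(n-1-rk)$. This operator
is therefore not invertible on $U$, and so for some $i$
\begin{equation}
\label{e1}
\lambda_i-i=n-1-rk=r(t-k)-1.
\end{equation}
Theorem \ref{t23} rules out both possibilities for $i$.
\vspace{0.2cm}

\noindent
{\bf Case 1:}\, $i=1$. The left side of (\ref{e1}) is $-2$ modulo $r$
and the right side is $-1$ modulo $r$. This is impossible, as $r\geq 2$.
\vspace{0.2cm}

\noindent
{\bf Case 2:}\, $i\geq 2$. The left side is at most
$\lambda_2-2\leq r-3$, while the right side is at least $r-1$, as $k<t$.
\vspace{0.2cm}

\noindent
Hence $W=0$.
\end{proof}

Theorem \ref{t12} requires two more lemmas. The first allows degree $t$
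in a symmetric set of variables. Its fully symmetric case is closely
related to work of Abdesselam and Chipalkatti on powers of binary forms
\cite{AC}.

\begin{lemma}
\label{l24}
Let $Q\in I$ be symmetric in $Z\subset[n]$. Suppose that its degree in
$x_i$ is at most $t$ for $i\in Z$ and less than $t$ for $i\notin Z$.
Then $Q=0$.
\end{lemma}

\begin{proof}
We use induction on $|Z|$. The case $Z=\emptyset$ is Theorem \ref{t11}.
Otherwise we may assume that $n\in Z$. By $(*)$ and Lemma \ref{l21},
$D_nQ$ satisfies the hypothesis with $Z\setminus\{n\}$ in place of $Z$.
So $D_nQ=0$.

Apply Lemma \ref{l22} with $k=t$. Here $L(s_{jn}Q)$ equals $L(Q)$ for
$j\in Z$ and is zero for $j\notin Z$. Thus $(|Z|-1)L(Q)=-L(Q)$, which
gives $L(Q)=0$. By symmetry $Q$ has degree less than $t$ in all
variables, and Theorem \ref{t11} applies.
\end{proof}

From now on $n$ is arbitrary. The second lemma lowers degrees.

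\begin{lemma}
\label{l25}
Let $Q\in I$ have degree at most $t$ in each variable. Let
$K\subset[n]$, $|K|\geq 2$ and $v\in K$. Suppose that $Q$ is
antisymmetric in $K\setminus\{v\}$ but not in $K$, and that $x_w-x_v$
divides $Q$ for some $w\in K\setminus\{v\}$. Then there is a nonzero
$Q'\in I$ with the following properties.
\begin{enumerate}
\item[(a)] The degree of $Q'$ in $x_i$ is less than $t$ for $i\in K$, and
is at most that of $Q$ for $i\notin K$.
\item[(b)] Let $i,j\notin K$ be distinct. If $x_i-x_j$ divides $Q$ then
it divides $Q'$, and if $s_{ij}Q=Q$ then $s_{ij}Q'=Q'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $m=|K|$ and let $\Delta$ be the polynomial of the complete graph on
$K$. By antisymmetry $Q$ is divisible by all differences within
$K\setminus\{v\}$, and by $x_w-x_v$ for every $w\in K\setminus\{v\}$. So
$Q=\Delta S$, where $S$ is symmetric in $K\setminus\{v\}$ and has degree
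at most $t-m+1$ in each variable of $K$. For $u\in K$ put $S_u=s_{uv}S$.
Every permutation $\sigma$ of $K$ sends $S_u$ to $S_{\sigma(u)}$. For
$0\leq h\leq m-2$ define
$$
Q_h=\Delta\sum_{u\in K}
\frac{x_u^h\,S_u}{\prod_{w\in K\setminus\{u\}}(x_u-x_w)}.
$$
Up to sign, the coefficient of $S_u$ is $x_u^h$ times the polynomial of
the complete graph on $K\setminus\{u\}$. This involves only the variables
of $K$, and has degree at most $m-2$ in each. Hence every $Q_h$ is a
polynomial satisfying (a) and (b).

To see that $Q_h\in I$, let $a$ be a $t$-equitable point. If two of its
coordinates in $K$ are equal then $Q_h(a)=0$, because $Q_h$ is
antisymmetric in $K$. Otherwise $\Delta(a)\neq 0$. Since
$\Delta S_u=\pm s_{uv}Q\in I$, every $S_u$ then vanishes at $a$, and so
does $Q_h$.

Finally, suppose that $Q_0=\cdots=Q_{m-2}=0$. View this as a linear
system in the $m$ unknowns $S_u$ over the field of rational functions.
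Up to scaling of the columns its matrix is a Vandermonde matrix, so its
rank is $m-1$. By Lagrange interpolation $(1,\ldots,1)$ is a solution.
Thus all the $S_u$ are equal. Then $S$ is symmetric in $K$ and $Q$ is
antisymmetric in $K$, contrary to the hypothesis. So some $Q_h$ is
nonzero, and we take it as $Q'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t12}]
Suppose that $G$ has no equitable $t$-coloring, that is, $P_G\in I$. We
use the following step repeatedly.

Let $Q\in I$ be nonzero and of degree at most $t$ in each variable. Let
$v_1,\ldots,v_\ell$ be a path so that each $x_{v_i}-x_{v_{i+1}}$ divides
$Q$, and suppose that $Q$ is not antisymmetric in
$\{v_1,\ldots,v_\ell\}$. Take the least $m$ for which $Q$ is not
antisymmetric in $K=\{v_1,\ldots,v_m\}$. Lemma \ref{l25} applies with
$v=v_m$. Replace $Q$ by $Q'$ and delete $K$ from the path. The variables
of $K$ now have degree less than $t$, and no other degree has increased.
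The factors $x_i-x_j$ and the symmetries $s_{ij}$ with $i,j\notin K$ are
retained.
\vspace{0.2cm}

\noindent
{\bf Case (i):}\, Let $Z$ be the set of vertices of degree $t$ that lie
on none of the paths. Start with $Q=\sum_\sigma \sigma P_G$, where
$\sigma$ ranges over the permutations of $Z$. Identifying the variables
of $Z$ turns $Q$ into $|Z|!$ times the corresponding restriction of
$P_G$. This is nonzero, as $Z$ is independent. So $Q$ is a nonzero member
of $I$ which is symmetric in $Z$ and divisible by the differences along
the paths.

Treat the paths one at a time, each ordered so that its last vertex has
degree less than $t$. Apply the step until the path is exhausted or $Q$
is antisymmetric in what is left of it. In the latter case all the
remaining variables of the path have the same degree in $Q$ as the last
one, which is less than $t$. At the end $Q$ is nonzero, symmetric in $Z$,
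and of degree less than $t$ outside $Z$. This contradicts Lemma
\ref{l24}.
\vspace{0.2cm}

\noindent
{\bf Case (ii):}\, Orient the cycle, and let $z$ be the vertex it misses.
Write $N[u]$ for the set consisting of $u$ and its neighbors. Some
neighbor $w$ of $z$ has a successor $z'$ on the cycle with
$N[z']\neq N[z]$. Otherwise, going around the cycle from a neighbor of
$z$, we would find $N[u]=N[z]$ for all $u$, and $G$ would be complete.

Start with $Q=P_G+s_{zz'}P_G\in I$. If $Q=0$, then by unique
factorization $s_{zz'}$ is an automorphism of $G$, and substituting
$x_z=x_{z'}$ shows that $zz'$ is an edge. This would give $N[z]=N[z']$,
so $Q\neq 0$. Open the cycle into a path whose last two vertices are $w$
and $z'$. Since $w$ is adjacent to both $z$ and $z'$, all differences
along this path divide $Q$.

A nonzero polynomial that is symmetric in $\{z,z'\}$ cannot be
antisymmetric in $\{w,z'\}$, because $s_{zz'}s_{wz'}$ has order $3$ and
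would multiply it by $-1$. Hence the step can be applied as long as $w$
is on the path. Consider the step that deletes $w$. If it deletes $z'$
as well, we obtain a contradiction to Lemma \ref{l24} with $Z=\{z\}$. If
it does not, we obtain one with $Z=\{z,z'\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c13}]
Let $G$ be connected and not complete, with maximum degree $t\geq 2$.

The vertices of any chordal graph can be ordered so that the earlier
neighbors of each vertex form a clique. Join each vertex to its first
later neighbor, if it has one. No two vertices choose the same neighbor:
they would be adjacent, and the earlier of them would then have an
earlier choice. This partitions the vertices into paths, each ending at
a vertex whose whole neighborhood is a clique. If $G$ is chordal, such an
end has degree less than $t$, since otherwise $G=K_{t+1}$. So (i) holds.

Suppose next that the vertices of degree $t$ induce a forest, and
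partition this forest into paths in the same way. The last vertex of each
path has at most one neighbor in the forest, and thus at least $t-1$
neighbors outside it. The vertices outside have degree at most $t-1$. By
Hall's Theorem the paths can be extended to distinct vertices outside the
forest, and (i) holds.

A non-regular Hamiltonian graph has a Hamilton path ending at a vertex of
degree less than $t$, which again gives (i). Finally, deleting any vertex
from a $4$-connected planar graph leaves a Hamiltonian graph. This is a
known consequence of Tutte's work on cycles in planar graphs, see
\cite{TY}, and it gives (ii).
\end{proof}

\section{Extension}

Theorem \ref{t11} applies to any requirement on the classes that can be
enforced by a polynomial of small degrees. Linear independence is such a
requirement, and this gives a Hajnal--Szemer\'edi Theorem for matroids.
The matrix in the proof is a variant of the usual representation of a
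matroid union.

\begin{prop}
\label{p31}
For $1\leq j\leq q$ let $M_j$ be a matroid on $V_j\subset[n]$,
representable over $\mathbb{C}$, so that $V_j$ is a union of $b_j$
independent sets. Suppose that
$$
\sum_{j:\ v\in V_j}(b_j-1)<t \qquad\mbox{for every } v\in[n].
$$
Then $[n]$ has an equitable partition into $t$ classes, each of which
meets every $V_j$ in an independent set of $M_j$.
\end{prop}

\begin{proof}
Fix $j$, put $b=b_j$, and let the vectors $e_v$, $v\in V_j$, represent
$M_j$. Consider the matrix with columns
$$
e_v\otimes(1,x_v,\ldots,x_v^{b-1}),\qquad v\in V_j.
$$
Partition $V_j$ into $b$ independent sets and substitute $x_v=i$ on the
$i$-th set. The vectors $(1,i,\ldots,i^{b-1})$, $1\leq i\leq b$, are
linearly independent, so the columns become independent as well. Hence
the matrix has a $|V_j|\times|V_j|$ minor $P_j$ which is a nonzero
polynomial. Each variable appears in only one column, so $P_j$ has degree
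at most $b-1$ in it. If the variables are equal on a dependent set of
$M_j$, then the corresponding columns are dependent and $P_j$ vanishes.
Now apply Theorem \ref{t11} to $P_1P_2\cdots P_q$.
\end{proof}

Taking a matroid of rank one on each edge of a graph recovers the
Hajnal--Szemer\'edi Theorem. One cannot deduce the proposition from that
theorem by replacing each $M_j$ with a graph of maximum degree $b_j-1$.
For example, the graphic matroid of $K_4$ has $b=2$. A graph replacing it
would need an edge inside each of its four three-element circuits, hence
at least four edges, and a matching on six elements has at most three.

We return now to graphs with a bounded number of disjoint cliques. If a
graph has no $s+1$ disjoint copies of $K_r$, then the polynomial of its
complement satisfies the hypothesis of the next proposition. The cases
$s=0$ and $r=2$ correspond to bounded clique number and bounded matching
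number.

\begin{prop}
\label{p32}
Let $r\geq 2$, $s\geq 0$ and $n\geq r(s+1)$. Suppose that a nonzero
$P\in\mathbb{C}[x_1,\ldots,x_n]$ vanishes at every point which is
constant on each of some $s+1$ disjoint $r$-subsets of $[n]$. Then $P$
has degree at least $\lfloor (n-s-1)/(r-1)\rfloor$ in some variable, and
this is best possible. Its total degree is at least
$$
\sum_{m=r(s+1)}^{n}\left\lfloor\frac{m-s-1}{r-1}\right\rfloor .
$$
\end{prop}

\begin{proof}
Put $t=\lfloor (n-s-1)/(r-1)\rfloor\geq s+1$, and suppose that $P$ has
degree less than $t$ in each variable. Assign values to all but
$(r-1)t+s+1$ of the variables so that $P$ stays nonzero. Then add $t-s-1$
variables on which it does not depend, making $rt$ variables in all. By
Theorem \ref{t11} the resulting polynomial is nonzero at a $t$-equitable
point. At least $s+1$ of the classes contain no added variable, which
contradicts the hypothesis.

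For sharpness, take the polynomial of $r-1$ disjoint cliques of nearly
equal sizes covering $n-s$ vertices. Among any $s+1$ disjoint $r$-sets,
one avoids the other $s$ vertices and so meets some clique twice.

If $n>r(s+1)$, the leading coefficient of $P$ with respect to a variable
of largest degree satisfies the hypothesis with $n-1$ variables. The
bound on the total degree follows by induction.
\end{proof}

For $s=0$ the sum is the number of edges in the complement of the
$(r-1)$-partite Tur\'an graph on $n$ vertices. Proposition \ref{p32}
therefore contains both Tur\'an's Theorem and the Hajnal--Szemer\'edi
Theorem.

The obstacle to proving the whole Chen--Lih--Wu Conjecture by this method
is that Lemma \ref{l25} may lose the factors $x_u-x_w$ with $u\in K$ and
$w\notin K$. Degree bounds alone do not suffice once two variables have
degree $t$: the polynomial $(x_1-x_2)(x_1+x_2-x_3-x_4)$ vanishes at all
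$2$-equitable points of $\mathbb{C}^4$.

\end{document}
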